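\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\id}{\mathrm{id}}

\title[Lelek's Confluent Image Problem]{Adjacent Functions and Lelek's Confluent Image Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every confluent image of a chainable continuum is chainable, answering a question posed by A.~Lelek in 1971.
The proof regards a chain cover as a stroll on a word whose letters are open sets, and shows that such strolls descend along the maps in question.
It follows that the pseudo-arc is the only non-degenerate hereditarily indecomposable continuum which is a continuous image of a chainable one.
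The underlying result is that every confluent map onto an atriodic tree-like continuum has approximate sections through any prescribed point.
From this we also deduce that confluent maps preserve span zero, and that the product of two confluent maps with chainable domains is confluent.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Ever since G.~Peano mapped the interval onto the square, topologists have asked which kinds of maps keep a thin space thin.
Among the thinnest of continua are the \emph{chainable} ones: those which can be covered by arbitrarily small open sets $C_1, \dots, C_k$ in such a way that $C_i$ meets $C_j$ just in case $|i-j| \leq 1$.
The arc, the $\sin(1/x)$-curve and the pseudo-arc are examples.
Two classical families of maps are known to preserve chainability:
(i) \emph{monotone} maps, by a theorem of R.~H.~Bing~\cite{bingSnake}; and
(ii) \emph{open} maps, by a theorem of I.~Rosenholtz~\cite{rosenholtz}.
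Both are included in a third family, introduced by J.~J.~Charatonik~\cite{charatonik}.
A surjective map $f\colon Y \to X$ of continua is \emph{confluent} if, for every subcontinuum $C$ of $X$, each component of $f^{-1}(C)$ is mapped onto $C$.
In 1971, A.~Lelek~\cite{lelek71} asked whether confluent maps preserve chainability.
The question was later included in the Houston Problem Book~\cite{houston} and has, to our knowledge, remained open.
Here we answer it affirmatively.

A good deal is known about a confluent image $X$ of a chainable continuum.
It is tree-like, as shown by T.~B.~McLean~\cite{mclean}, and it is easily seen to be atriodic (see Sec.~\ref{sec:prelim} for definitions).
If $X$ is hereditarily decomposable, these properties imply chainability~\cite{bingSnake}; in general they do not, by an example of W.~T.~Ingram~\cite{ingram}.
Moreover, $X$ is \emph{weakly chainable}, that is, a continuous image of a chainable continuum.
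P.~Minc~\cite{minc} proved that an atriodic, weakly chainable inverse limit of trees is chainable provided the bonding maps are simplicial, and L.~Oversteegen and E.~Tymchatyn~\cite{ot83} obtained related results under assumptions on the proper subcontinua.
Yet the three properties together are still not enough.
L.~Hoehn~\cite{hoehn} constructed a non-chainable continuum of span zero, and every continuum of span zero is atriodic, tree-like and weakly chainable~\cite{lelek64,lelek79,ot84}.

One special case has attracted attention in its own right.
H.~Cook~\cite{cook} observed that \emph{every} map of a continuum onto a hereditarily indecomposable continuum is confluent.
Lelek's question therefore includes the question of whether a non-degenerate, hereditarily indecomposable, weakly chainable continuum must be a pseudo-arc.
The strongest result we know of in this direction is that of Hoehn and Oversteegen~\cite{ho}, who reached this conclusion under the stronger hypothesis of span zero, and thereby classified the homogeneous plane continua.

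Our use of strolls on words is suggested by the work of B.~Bednarczyk, D.~Kojelis and I.~Pratt-Hartmann~\cite{bkp} on the adjacent fragment of first-order logic.
Those authors call a sequence of positions in a word \emph{adjacent} if successive terms differ by at most one, and picture it as a stroll on the word.
The letters read during a stroll need not determine the positions visited.
In their example, the strolls $1234345$ and $1232345$ on $abcbd$ both yield $abcbcbd$; the extent of this ambiguity is determined in~\cite{walking}.
Their decision procedure discards one variable at a time, retaining only the finite set of types which that variable can realize, and afterwards restores it by selecting witnesses that do not clash.

We treat Lelek's question in terms of strolls.
A chain covering $Y$ projects to a word whose letters are small open subsets of $X$, and it suffices to make $X$ itself stroll on that word.
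A loose analogue of the discarded variable is the point of $Y$.
Each point of $X$ then has a set of possible positions, or witnesses, and we must select a position for it continuously.
Both of the main steps rest on attaching a finite set of types to each point of $X$.
What we take from~\cite{bkp} is the picture of strolls; since our letters overlap, the theorems on words used there do not apply, and we do not invoke them.
We should add that words of open sets are familiar to topologists as \emph{weak chains}~\cite{lelek62}, and adjacent functions between chains as \emph{patterns}.

The central result of the paper (Theorem~\ref{thm:sections}) is that a confluent map onto an atriodic tree-like continuum has approximate sections through any given point.
Its closest antecedents are G.~T.~Whyburn's theorem on lifting dendrites along light open maps~\cite{whyburn}, and the theorem of~\cite{ho} on lifting hereditarily indecomposable continua into neighbourhoods of separators.
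It implies that strolls descend along such maps (Theorem~\ref{thm:words}), and so answers both of the above questions (Theorems~\ref{thm:lelek} and~\ref{thm:pseudoarc}).
It also settles the companion question~\cite{houston} of whether confluent maps preserve span zero (Theorem~\ref{thm:span}).

We proceed as follows.
Sec.~\ref{sec:prelim} collects the facts about continua that we require.
Sec.~\ref{sec:strolls} expresses chainability in terms of strolls, and strolls in terms of real-valued maps.
Sec.~\ref{sec:two} shows that, where approximate sections through single points exist, they can be made exact at a second point.
Sec.~\ref{sec:global} uses this to build sections over the whole continuum, and derives the answer to Lelek's question.
Sec.~\ref{sec:hi} deals with hereditarily indecomposable continua, and Sec.~\ref{sec:ext} with products and span.

\section{Preliminaries}
\label{sec:prelim}

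All spaces are metric, with distance written $d$, and a \emph{map} is a continuous function.
Products carry the maximum metric.
A \emph{continuum} is a non-empty compact connected space; it is \emph{degenerate} if it has just one point.
We use the following standard facts.
The first three may be found in~\cite{nadler,whyburn}, and the fourth is J.~Dugundji's extension theorem~\cite{dugundji}.
\begin{enumerate}
\item[(F1)] If $A$ is a closed proper subset of a continuum $C$, then every component of $A$ meets $\cl{C \setminus A}$.
\item[(F2)] If $C$ is a component of a compact space $A$, and $N$ is an open set including $C$, then $A$ is the union of disjoint closed sets $P$ and $Q$ with $C \subseteq P \subseteq N$.
\item[(F3)] If a non-empty family of closed subsets of a compact space is closed under intersections of decreasing sequences, then it has a minimal member.
\item[(F4)] A map from a closed subset of a space into a normed space extends to the whole space.
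\end{enumerate}

By a \emph{cover} of a continuum we mean a finite indexed family of non-empty open sets whose union is that continuum.
Its \emph{mesh} is the greatest diameter of any member.
Its \emph{graph} has the members as vertices, two of them being joined if they intersect; this graph is necessarily connected.
A continuum is \emph{chainable} (respectively, \emph{tree-like}) if it has covers of arbitrarily small mesh whose graphs are paths (respectively, trees).
When the graph of a cover is a tree, no point lies in three members.
Chainable continua are tree-like, and so are subcontinua of tree-like continua.

It is well known that a tree-like continuum $X$ is \emph{hereditarily unicoherent}: the intersection of any two subcontinua is connected.
Hence, for any $x,y \in X$, there is a least subcontinuum containing $x$ and $y$, which we denote by $I(x,y)$.
If $m \in I(x,y)$, then $I(x,m) \subseteq I(x,y)$.
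We call a continuum \emph{atriodic} if, of any three subcontinua having a common point, one is included in the union of the other two.

Observe that a surjective map $f\colon Y \to X$ of continua is confluent just in case, for every subcontinuum $C$ of $X$ and every $y \in f^{-1}(C)$, some subcontinuum of $Y$ containing $y$ is mapped onto $C$.
In particular, compositions of confluent maps are confluent.
McLean's theorem~\cite{mclean} states that every confluent image of a tree-like continuum is tree-like.

\begin{lemma}
\label{lma:image}
Every chainable continuum is atriodic and tree-like. Every confluent image of an atriodic tree-like continuum is atriodic and tree-like.
\end{lemma}
\begin{proof}
Suppose a chainable continuum has subcontinua $C_1, C_2, C_3$ with a common point, and that each $C_i$ has a point $p_i$ lying in neither of the others.
Take a chain cover so fine that, for each $i$, no member containing $p_i$ meets either of the other two subcontinua.
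The positions of the members meeting $C_i$ form an interval of integers.
We thus obtain three intervals with a common element, none of them included in the union of the other two, which is impossible.

Now let $f\colon Y \to X$ be confluent, with $Y$ atriodic and tree-like.
Then $X$ is tree-like by McLean's theorem.
Given subcontinua $C_1,C_2,C_3$ of $X$ with a common point $f(y)$, choose subcontinua $B_1,B_2,B_3$ of $Y$ containing $y$ with $f(B_i) = C_i$.
One of the $B_i$ is included in the union of the other two, and hence so is the corresponding $C_i$.
\end{proof}

\section{Strolls on words}
\label{sec:strolls}

Let $X$ be a continuum.
A \emph{word over} $X$ is a finite sequence $\bar{U} = U_1 \cdots U_k$ of open subsets of $X$, called its \emph{letters}.
The letters may overlap or be repeated in any way.
If $\cV$ is a cover of $X$, say that a function $h\colon \cV \to \{1, \dots, k\}$ is \emph{adjacent} if $|h(V) - h(V')| \leq 1$ whenever $V$ meets $V'$.
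When the graph of $\cV$ is a path, this is the notion employed in~\cite{bkp}.
We say that $X$ \emph{strolls on} $\bar{U}$ if there exist a cover $\cV$ and an adjacent function $h$ such that $V \subseteq U_{h(V)}$ for all $V \in \cV$.

\begin{lemma}
\label{lma:chain}
A continuum is chainable if and only if, for every $\eps>0$, it strolls on a word all of whose letters have diameter less than $\eps$.
\end{lemma}
\begin{proof}
A continuum strolls on any chain which covers it.
Conversely, given $\cV$ and $h$ as above, let $V_i$ be the union of the members of $\cV$ on which $h$ takes the value $i$.
Then $V_i \subseteq U_i$, and $V_i \cap V_j = \emptyset$ whenever $|i-j|>1$.
The non-empty sets $V_i$ form a cover whose graph is a connected subgraph of a path, and therefore a path.
\end{proof}

It is convenient to let positions vary continuously.
Setting $U_i = \emptyset$ for integers $i$ outside the range $1 \leq i \leq k$, define
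\begin{equation*}
\Omega(\bar{U}) = \{ (x,t) \in X \times \R \mid x \in U_i \text{ for every integer $i$ with } |t-i| \leq \tfrac12 \}.
\end{equation*}
This set is open, since its complement is the locally finite union of the closed sets $(X \setminus U_i) \times [i-\frac12, i+\frac12]$.

\begin{lemma}
\label{lma:graph}
A continuum $X$ strolls on $\bar{U}$ if and only if $\Omega(\bar{U})$ includes the graph of some map $s\colon X \to \R$.
\end{lemma}
\begin{proof}
Given $\cV$ and $h$, take a partition of unity $(\phi_V)_{V \in \cV}$ subordinate to $\cV$, and put $s = \sum_V h(V)\phi_V$.
Fix $x \in X$.
On the members of $\cV$ containing $x$, the function $h$ takes either a single value $i$, or two values $i$ and $i+1$.
In the first case, $s(x) = i$ and $x \in U_i$; in the second, $i \leq s(x) \leq i+1$ and $x \in U_i \cap U_{i+1}$.
Either way, $(x,s(x)) \in \Omega(\bar{U})$.

Conversely, given $s$, let $V_i = \{x \in U_i \mid |s(x)-i|<1\}$.
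These open sets exhaust $X$, as we see by taking $i$ to be an integer nearest to $s(x)$.
If $V_i$ meets $V_j$, then $|i-j|<2$.
Hence the function $V_i \mapsto i$, defined on the non-empty $V_i$, is as required.
\end{proof}

Now let $f\colon Y \to X$ be a surjective map of continua, and write $f^{-1}\bar{U}$ for the word $f^{-1}(U_1) \cdots f^{-1}(U_k)$ over $Y$.
Directly from the definition,
\begin{equation}
\label{eq:pullback}
(y,t) \in \Omega(f^{-1}\bar{U}) \quad\Leftrightarrow\quad (f(y),t) \in \Omega(\bar{U}).
\end{equation}
Suppose $Y$ strolls on $f^{-1}\bar{U}$, and let $g\colon Y \to \R$ be the map given by Lemma~\ref{lma:graph}.
Each $x \in X$ then has a non-empty set $g(f^{-1}(x))$ of permissible positions.
If $f$ is open, the least of these depends continuously on $x$, and Rosenholtz's theorem follows.

For general $f$, there may be no continuous choice at all.
Let $X$ be an arc, covered from left to right by a chain of open intervals $a,b,c,d,e$, with each end-point lying in only one of them, and let $\bar{U} = abcdcbcde$.
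An arc $Y$ can be mapped onto $X$ in a zigzag so that it strolls on $f^{-1}\bar{U}$.
But $X$ does not stroll on $\bar{U}$.
A map $s$ as in Lemma~\ref{lma:graph} would have to take the value $4$ and, further to the right, the value $6$, so that a point of $d$ would precede a point of $b$.
The next two sections show that confluence excludes every obstruction of this kind.

\section{Sections through two points}
\label{sec:two}

Throughout this section and the next, fix an atriodic tree-like continuum $X$, a confluent map $f\colon Y \to X$ from a continuum $Y$, and a map $g \colon Y \to E$ into a real normed space.
(For Lelek's question, the case $E = \R$ suffices.)
Define the compact set
\begin{equation*}
Z = \{(f(y),g(y)) \mid y \in Y\} \subseteq X \times E,
\end{equation*}
and fix an open subset $\Omega$ of $X \times E$ including $Z$.
We say that a point $(x,t)$ lies \emph{over} $x$, and over any set containing $x$.
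If $(x,t) \in Z$, we call $t$ a \emph{witness} for $x$.
Confluence will be used only through the following immediate consequence.
\begin{enumerate}
\item[(C)] If $z \in Z$ lies over a subcontinuum $C$ of $X$, then some subcontinuum of $Z$ contains $z$ and has projection $C$ in $X$.
\end{enumerate}

A \emph{section} over a closed set $L \subseteq X$ is a map $s\colon L \to E$ whose graph is included in $\Omega$.
It \emph{passes through} the points of its graph, and it is \emph{exact at} $p \in L$ if $s(p)$ is a witness for $p$.
Call a subcontinuum $L$ of $X$ \emph{liftable} if, for every $z \in Z$ lying over $L$, some section over $L$ passes through $z$.
Degenerate subcontinua are liftable, and our goal is to show that $X$ is.
Table~\ref{table:notation} lists the terminology for reference.

\begin{table}[t]
\begin{tabular}{c|l}
$I(x,y)$ & the least subcontinuum of $X$ containing $x$ and $y$\\
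$Z$ & the set of pairs $(f(y),g(y))$ for $y \in Y$\\
$\Omega$ & a fixed open neighbourhood of $Z$ in $X \times E$\\
witness for $x$ & any $t$ such that $(x,t) \in Z$\\
section over $L$ & a map $L \to E$ with graph included in $\Omega$\\
$s$ exact at $p$ & $(p,s(p)) \in Z$\\
$L$ liftable & each point of $Z$ over $L$ lies on a section over $L$
\end{tabular}
\medskip
\caption{Terminology of Secs.~\ref{sec:two} and~\ref{sec:global}.}
\label{table:notation}
\end{table}

Two strolls on an ordinary word can be spliced at any moment when they occupy the same position.
The same is true of sections.

\begin{lemma}
\label{lma:splice}
Let $L$ be a subcontinuum of $X$, let $x,y \in L$, and let $m \in I(x,y)$.
If $s$ and $s'$ are sections over $L$ with $s(m) = s'(m)$, then some section over $L$ agrees with $s$ at $x$ and $m$, and with $s'$ at $y$.
\end{lemma}
\begin{proof}
If $m=x$, take $s'$, and if $m=y$, take $s$.
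Otherwise, since $\Omega$ is open, $m$ has an open neighbourhood $V$ in $L$, containing neither $x$ nor $y$, such that $(p,t) \in \Omega$ whenever $p \in V$ and $t$ lies on the segment from $s(p)$ to $s'(p)$.
Every subcontinuum containing $x$ and $y$ contains $m$, so the component of $x$ in $L \setminus V$ does not contain $y$.
By (F2), $L \setminus V$ is the union of disjoint closed sets $P$ and $Q$ with $x \in P$ and $y \in Q$.
Let $\lambda\colon L \to [0,1]$ be a map equal to $0$ on $P$ and to $1$ on $Q$.
Then $(1-\lambda)s + \lambda s'$ is the required section.
\end{proof}

The values of a section need not be close to witnesses: $(p,t)$ may belong to $\Omega$ merely because $t$ is a witness for some point near $p$.
A section which has strayed in this way may be impossible to continue.
The next lemma allows us to return to a witness at any point we choose, with no enlargement of $\Omega$.

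\begin{lemma}
\label{lma:two}
Let $L$ be a liftable subcontinuum of $X$, let $z \in Z$ lie over $L$, and let $y \in L$.
Then some section over $L$ passes through $z$ and is exact at $y$.
\end{lemma}
\begin{proof}
All sections in this proof are over $L$. Let $z$ lie over $x$.
By a \emph{tube} we mean a subset of $\Omega$ of the form
\begin{equation*}
\{(p,t) \in L \times E \mid \norm{t-s(p)} < \eta\},
\end{equation*}
where $s$ is a section and $\eta>0$.
A tube is open in $L \times E$, and its part over any point is convex.
Through any one point of a tube, and through any two lying over distinct points of $L$, there passes a section whose graph stays in that tube: simply add to $s$ a map with values on the segment joining the two displacements required.
By compactness, the graph of every section is included in a tube.
Since $L$ is liftable, the compact set $Z \cap (L \times E)$ is therefore included in the union of finitely many tubes $T_1, \dots, T_n$.

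Call a point of $L \times E$ \emph{reachable} if some section passes through both it and $z$.
For each $p \in L$ we record which tubes can be reached on the way from $x$ to $p$, forgetting where they were reached:
\begin{equation*}
H(p) = \{ i \mid \text{$T_i$ contains a reachable point lying over $I(x,p)$} \}.
\end{equation*}
These finite sets have the following properties.
\begin{enumerate}
\item[(H1)] If $m \in I(x,p)$, then $H(m) \subseteq H(p)$.
\item[(H2)] If $p \neq x$ and $i \in H(p)$, then every point of $T_i$ lying over $p$ is reachable.
\end{enumerate}
The first is immediate.
For the second, let $(p,t) \in T_i$, and take a section $s$ through $z$ and a point $m \in I(x,p)$ with $(m,s(m)) \in T_i$.
If $m \neq p$, take a section $s'$ through $(m,s(m))$ and $(p,t)$, and apply Lemma~\ref{lma:splice}.
If $m=p$, take a section $s'$ through $(p,t)$ with graph in $T_i$.
Let $N$ be an open neighbourhood of $p$ in $L$, not containing $x$, over which the graph of $s$ lies in $T_i$, and let $\lambda\colon L \to [0,1]$ be a map equal to $1$ at $p$ and to $0$ outside $N$.
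Then $(1-\lambda)s+\lambda s'$ is a section through $z$ and $(p,t)$.
This proves (H2).

Call $p \in L$ \emph{good} if some point of $Z$ lying over $p$ is reachable, and \emph{bad} otherwise.
Thus $x$ is good, and the lemma asserts that there are no bad points.
Suppose there are, and choose a bad point $q$ for which $H = H(q)$ has least cardinality.
Let $G$ and $D$ be the sets of good and bad points of $I(x,q)$, respectively.
By (H1) and the choice of $q$, we have $H(m) = H$ for all $m \in D$.
Define the open subsets
\begin{equation*}
T^+ = \bigcup_{i \in H} T_i, \qquad T^- = \bigcup_{i \notin H} T_i
\end{equation*}
of $L \times E$.
By the definition of $H$, no reachable point lying over $I(x,q)$ belongs to $T^-$.
By (H2), every point of $T^+$ lying over $D$ is reachable.
Hence no point of $T^+ \cap T^-$ lies over $D$.
Since $T^+ \cap T^-$ is open, none lies over $\cl{D}$ either.

Let $C$ be the component of $q$ in $\cl{D}$.
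We claim that $C$ meets $\cl{G}$.
If $\cl{D} = I(x,q)$, this holds because $x \in C$; otherwise it follows from (F1).
So take points $m_1, m_2, \dots$ of $G$ converging to a point of $C$, and for each $j$ let $z_j$ be a reachable point of $Z$ lying over $m_j$.
Passing to a subsequence, we may suppose that the $z_j$ converge to a point $z^* \in Z$, which lies over $C$.
No $z_j$ belongs to the open set $T^-$, so neither does $z^*$.
Thus $z^* \in T^+$.

By (C), there is a subcontinuum $B$ of $Z$ containing $z^*$ and having projection $C$.
The open sets $T^+$ and $T^-$ cover $B$, and have no common point in $B$, since $C \subseteq \cl{D}$.
As $B$ is connected, $B \subseteq T^+$.
But $B$ has a point lying over $q$, and by (H2) that point is reachable.
This contradicts the assumption that $q$ is bad.
\end{proof}

\section{Sections over the whole continuum}
\label{sec:global}

We shall show that there can be no minimal non-liftable subcontinuum of $X$.
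For Lemmas~\ref{lma:type}--\ref{lma:step}, then, let $K$ be a non-degenerate subcontinuum of $X$ all of whose proper subcontinua are liftable.
Open sets, closures and interiors are understood relative to $K$.
Since $Z$ is compact, we may fix $\eps>0$ such that, for $p' \in X$ and $t' \in E$,
\begin{equation}
\label{eq:eps}
(p,t) \in Z,\quad d(p,p')<\eps, \quad \norm{t-t'}<\eps \qquad\Rightarrow\qquad (p',t') \in \Omega.
\end{equation}
The plan is to assemble a section over $K$ from sections over proper subcontinua, changing from one to the next only where the current value is close to a witness.

We first find a place where such changes can safely be made.
The following is an elementary form of M.~K.~Fort's theorem on semi-continuous functions~\cite{fort}.

\begin{lemma}
\label{lma:type}
There is a non-empty open set $W \subseteq K$ such that, for all $p,p' \in W$, every witness for $p$ is at distance less than $\eps/4$ from some witness for $p'$.
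\end{lemma}
\begin{proof}
Cover $g(Y)$ by finitely many closed sets $E_1, \dots, E_r$ of diameter less than $\eps/4$.
For $p \in K$, let $S(p)$ be the set of indices $j$ such that $p$ has a witness in $E_j$.
Choose $p_0 \in K$ for which $S(p_0)$ has least cardinality, and put $W = \{p \in K \mid S(p) \subseteq S(p_0)\}$.
This set is open, being obtained from $K$ by removing the compact sets $f(g^{-1}(E_j))$ for $j \notin S(p_0)$.
By the choice of $p_0$, the function $S$ is constant on $W$, and the lemma follows.
\end{proof}

Lemma~\ref{lma:two} secures exactness at only one point at a time.
That is enough because, in an atriodic continuum, two points suffice to block all exits.

\begin{lemma}
\label{lma:exits}
For every $x \in K$ there exist a proper subcontinuum $L$ of $K$ containing $x$, and points $y_1,y_2 \in (L \cap W) \setminus \{x\}$, such that:
\textup{(i)} every subcontinuum of $K$ containing $x$ but neither $y_1$ nor $y_2$ is included in $L$; and
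\textup{(ii)} either $y_1=y_2$ or $x \in I(y_1,y_2)$.
\end{lemma}
\begin{proof}
Since $K$ has no isolated points, there are non-empty open sets $W_1$ and $W_2$ with $\cl{W_2} \subseteq W_1$ and $\cl{W_1} \subseteq W \setminus \{x\}$.
Let $L$ be the component of $x$ in $K \setminus W_2$, and $C_1$ the component of $x$ in $K \setminus W_1$.
Thus $C_1 \subseteq L \neq K$, and by (F1) we may pick $y_1 \in C_1 \cap \cl{W_1}$.
If every subcontinuum of $K$ containing $x$ but not $y_1$ is disjoint from $W_2$, set $y_2=y_1$, and we are done.

Otherwise, some subcontinuum $C$ of $K$ contains $x$, omits $y_1$ and meets $W_2$.
Let $C_2$ be the component of $x$ in $C \setminus W_2$.
Thus $C_2 \subseteq L$, and by (F1) we may pick $y_2 \in C_2 \cap \cl{W_2}$.
We have $y_1 \notin C_2$, and also $y_2 \notin C_1$, since $y_2 \in W_1$.

For (i), let $C_3$ be a subcontinuum of $K$ containing $x$ but neither $y_1$ nor $y_2$.
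Of the continua $C_1$, $C_2$, $C_3$, all of which contain $x$, only the first contains $y_1$ and only the second contains $y_2$.
Since $X$ is atriodic, $C_3 \subseteq C_1 \cup C_2 \subseteq L$.

For (ii), let $J = I(y_1,y_2)$, so that $J \subseteq C_1 \cup C_2$.
As $J$ is connected, the non-empty closed sets $J \cap C_1$ and $J \cap C_2$ intersect.
By hereditary unicoherence, then, $J \cap C_1$, $J \cap C_2$ and $C_1 \cap C_2$ are three continua with a common point.
Again, only the first contains $y_1$ and only the second contains $y_2$.
Hence the third is included in the union of the first two, and so $x \in J$.
\end{proof}

Define a \emph{patch} to be a triple $(\sigma,P,Q)$, where $\sigma\colon K \to E$ is a map and $P$, $Q$ are disjoint closed subsets of $K$, such that:
\begin{enumerate}
\item[(P1)] the restriction of $\sigma$ to $P$ is a section;
\item[(P2)] every $p \in K \setminus (P \cup Q)$ has a witness at distance less than $\eps/2$ from $\sigma(p)$.
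\end{enumerate}
Informally, $\sigma$ may be followed throughout $P$, and is close to a witness wherever $P$ is left by a small step.

\begin{lemma}
\label{lma:patch}
If $(x,t) \in Z$ and $x \in K$, then there is a patch $(\sigma,P,Q)$ such that $x$ is in the interior of $P$ and $\sigma(x) = t$.
\end{lemma}
\begin{proof}
Take $L$, $y_1$ and $y_2$ as in Lemma~\ref{lma:exits}.
Being a proper subcontinuum of $K$, $L$ is liftable.
By Lemma~\ref{lma:two}, there are sections $s_1$ and $s_2$ over $L$, both passing through $(x,t)$, which are exact at $y_1$ and $y_2$, respectively.
If $y_1=y_2$, let $\sigma = s_1$.
Otherwise $x \in I(y_1,y_2)$, and Lemma~\ref{lma:splice} yields a section $\sigma$ over $L$ agreeing with $s_1$ at $y_1$ and $x$, and with $s_2$ at $y_2$.
In either case, $\sigma$ passes through $(x,t)$ and is exact at both $y_1$ and $y_2$.
Extend it to a map $\sigma\colon K \to E$ by (F4).
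The set $N = \{p \in K \mid (p,\sigma(p)) \in \Omega\}$ is open and includes $L$.

For $i=1,2$, let $V_i \subseteq W$ be an open neighbourhood of $y_i$ such that $x \notin \cl{V_i}$ and $\norm{\sigma(p)-\sigma(y_i)}<\eps/4$ for all $p \in V_i$.
Put $V = V_1 \cup V_2$.
Since $\sigma(y_i)$ is a witness for $y_i$, Lemma~\ref{lma:type} shows that every $p \in V$ has a witness at distance less than $\eps/2$ from $\sigma(p)$.

The component of $x$ in $K \setminus V$ omits $y_1$ and $y_2$, and so is included in $L$, by Lemma~\ref{lma:exits}(i).
By (F2), $K \setminus V$ is the union of disjoint closed sets $P$ and $Q$ with $x \in P \subseteq N$.
Then $(\sigma,P,Q)$ is a patch, and $K \setminus (\cl{V} \cup Q)$ is an open neighbourhood of $x$ included in $P$.
\end{proof}

Different patches may disagree badly where they overlap.
We avoid clashes by allotting them to the members of a tree cover, working outwards from a root.

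\begin{lemma}
\label{lma:step}
The continuum $K$ is liftable.
\end{lemma}
\begin{proof}
Let $(x_0,t_0) \in Z$ with $x_0 \in K$.
To any patch $(\sigma,P,Q)$, associate the set of pairs $(p,t)$ such that $p$ is in the interior of $P$ and $\norm{t-\sigma(p)}<\eps/2$.
These sets are open in $K \times E$, and by Lemma~\ref{lma:patch} they cover the compact set $Z \cap (K \times E)$.
Choose finitely many patches $(\sigma_i,P_i,Q_i)$, for $0 \leq i \leq n$, whose associated sets still cover it, with $x_0$ in the interior of $P_0$ and $\sigma_0(x_0) = t_0$.
Using a Lebesgue number for (a) and compactness for the rest, pick $\delta$, with $0<\delta<\eps$, such that every set $A \subseteq K$ of diameter less than $\delta$ satisfies the following conditions.
\begin{enumerate}
\item[(a)] If $t$ is a witness for some point of $A$, then, for some $j$, we have $A \subseteq P_j$ and $\norm{t-\sigma_j(p')}<\eps/2$ for all $p' \in A$.
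\item[(b)] For all $i$ and all $p,p' \in A$, we have $\norm{\sigma_i(p)-\sigma_i(p')}<\eps/2$.
\item[(c)] For no $i$ does $A$ meet both $P_i$ and $Q_i$.
\item[(d)] If $x_0 \in A$, then $A \subseteq P_0$.
\end{enumerate}

Since $K$ is tree-like, it has a cover $\cV$ of mesh less than $\delta$ whose graph is a tree.
Take as the root a member $A_0$ containing $x_0$.
Proceeding outwards, we assign to each $A \in \cV$ an index $i(A)$ such that $A \subseteq P_{i(A)}$.
By (d), we may set $i(A_0)=0$.
Now suppose the parent of $A$ has been assigned the index $i$.
If $A \subseteq P_i$, set $i(A)=i$.
If not, pick $p \in A \setminus P_i$.
As $A$ meets its parent, it meets $P_i$, whence $p \notin Q_i$ by (c).
By (P2), $p$ has a witness $t$ with $\norm{t-\sigma_i(p)}<\eps/2$.
Set $i(A)=j$, where $j$ is given by (a).
In this second case, (a) and (b) show that, for every $p' \in A$, both $\sigma_i(p')$ and $\sigma_j(p')$ are at distance less than $\eps$ from $t$.
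Since $d(p,p')<\eps$, it follows from~\eqref{eq:eps} that
\begin{equation}
\label{eq:convex}
\big(p',\ (1-\lambda)\sigma_i(p') + \lambda\sigma_j(p')\big) \in \Omega \qquad \text{for all $p' \in A$ and $0 \leq \lambda \leq 1$.}
\end{equation}

Let $(\phi_A)_{A \in \cV}$ be a partition of unity subordinate to $\cV$ with $\phi_{A_0}(x_0)=1$.
(To obtain one, first delete $x_0$ from every member other than $A_0$.)
Define
\begin{equation*}
s = \sum_{A \in \cV} \phi_A\, \sigma_{i(A)}.
\end{equation*}
Then $s\colon K \to E$ is a map, and $s(x_0)=t_0$.
Any point $p' \in K$ lies either in one member of $\cV$, or in exactly two, which are then parent and child.
If all the members containing $p'$ have the same index $i$, then $p' \in P_i$ and $s(p') = \sigma_i(p')$, so that $(p',s(p')) \in \Omega$ by (P1).
Otherwise, $(p',s(p')) \in \Omega$ by~\eqref{eq:convex}.
Thus $s$ is a section over $K$ passing through $(x_0,t_0)$.
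\end{proof}

It remains to check that a non-liftable continuum would include a minimal one.

\begin{lemma}
\label{lma:limit}
The intersection of a decreasing sequence of non-liftable subcontinua of $X$ is a non-liftable subcontinuum.
\end{lemma}
\begin{proof}
Let $K_1 \supseteq K_2 \supseteq \cdots$ be non-liftable.
Their intersection $M$ is a continuum.
For each $n$, take a point $(x_n,t_n)$ of $Z$ lying over $K_n$ through which no section over $K_n$ passes.
Passing to a subsequence, suppose these points converge to $(x,t) \in Z$; then $x \in M$.
If $M$ is liftable, take a section over $M$ through $(x,t)$, and extend it to a map $s \colon X \to E$.
For some $\eta>0$, all points at distance less than $2\eta$ from the graph of $s$ over $M$ belong to $\Omega$.
For large $n$, every point of the graph of $s$ over $K_n$ is at distance less than $\eta$ from its graph over $M$, and moreover $\norm{t_n-s(x_n)}<\eta$.
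But then $p \mapsto s(p) + t_n - s(x_n)$ is a section over $K_n$ through $(x_n,t_n)$, a contradiction.
\end{proof}

We can now draw the promised conclusions.

\begin{theorem}
\label{thm:sections}
Let $f\colon Y \to X$ be a confluent map of continua, with $X$ atriodic and tree-like, and let $g\colon Y \to E$ be a map into a normed space.
Let $\Omega$ be an open subset of $X \times E$ containing $(f(y),g(y))$ for all $y \in Y$.
Then, for every $y_0 \in Y$, there is a map $s\colon X \to E$ with graph included in $\Omega$ such that $s(f(y_0)) = g(y_0)$.
\end{theorem}
\begin{proof}
The assertion is that $X$ is liftable.
If it is not, then, by Lemma~\ref{lma:limit} and (F3), it has a minimal non-liftable subcontinuum $K$.
This continuum is non-degenerate, and all its proper subcontinua are liftable.
By Lemma~\ref{lma:step}, it is liftable after all.
\end{proof}

\begin{theorem}
\label{thm:words}
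Let $f\colon Y \to X$ be a confluent map of continua, with $X$ atriodic and tree-like, and let $\bar{U}$ be a word over $X$.
Then $X$ strolls on $\bar{U}$ if and only if $Y$ strolls on $f^{-1}\bar{U}$.
\end{theorem}
\begin{proof}
If $X$ strolls on $\bar{U}$, pull the relevant cover back to $Y$.
Conversely, if $Y$ strolls on $f^{-1}\bar{U}$, then, by Lemma~\ref{lma:graph} and~\eqref{eq:pullback}, there is a map $g \colon Y \to \R$ with $(f(y),g(y)) \in \Omega(\bar{U})$ for all $y \in Y$.
By Theorem~\ref{thm:sections}, $\Omega(\bar{U})$ includes the graph of a map $X \to \R$.
Now apply Lemma~\ref{lma:graph} again.
\end{proof}

\begin{theorem}
\label{thm:lelek}
Every confluent image of a chainable continuum is chainable.
\end{theorem}
\begin{proof}
Let $f\colon Y \to X$ be confluent, with $Y$ chainable, and let $\eps>0$.
By uniform continuity, $Y$ is covered by a chain $C_1, \dots, C_k$ such that each $f(C_i)$ has diameter less than $\eps/3$.
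Let $U_i$ be the open $\eps/3$-neighbourhood of $f(C_i)$ in $X$, and let $\bar{U} = U_1 \cdots U_k$.
The letters of $\bar{U}$ have diameter less than $\eps$, and $Y$ strolls on $f^{-1}\bar{U}$.
By Lemma~\ref{lma:image}, $X$ is atriodic and tree-like, so by Theorem~\ref{thm:words} it strolls on $\bar{U}$.
Hence $X$ is chainable, by Lemma~\ref{lma:chain}.
\end{proof}

\section{The hereditarily indecomposable case}
\label{sec:hi}

A continuum is \emph{hereditarily indecomposable} if, whenever two of its subcontinua intersect, one includes the other.
Bing~\cite{bingHI} proved that there is, up to homeomorphism, exactly one non-degenerate continuum which is both chainable and hereditarily indecomposable, namely the pseudo-arc.
We can now replace chainability by weak chainability in this characterization.

\begin{theorem}
\label{thm:pseudoarc}
Every non-degenerate, hereditarily indecomposable, weakly chainable continuum is homeomorphic to the pseudo-arc.
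\end{theorem}
\begin{proof}
Let $f$ map a chainable continuum $Y$ onto a non-degenerate, hereditarily indecomposable continuum $X$.
By Theorem~\ref{thm:lelek} and Bing's theorem, it suffices to recall Cook's observation~\cite{cook} that $f$ is confluent.
Let $C$ be a subcontinuum of $X$, and $B$ a component of $f^{-1}(C)$; we may assume $B \neq Y$.
For $\eta>0$, let $B_\eta$ be the component including $B$ of the closed $\eta$-neighbourhood of $B$.
When $\eta$ is small, $B_\eta \neq B$, by (F1).
Hence the continuum $f(B_\eta)$ meets $C$ without being included in it, and therefore includes $C$.
Letting $\eta$ tend to $0$, we obtain $f(B)=C$.
\end{proof}

Since continua of span zero are weakly chainable~\cite{ot84}, Theorem~\ref{thm:pseudoarc} contains the characterization of the pseudo-arc given in~\cite{ho}.
Our proof makes no use of that result.

\section{Extending the preservation theorem}
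\label{sec:ext}

So far we have needed Theorem~\ref{thm:sections} only for real-valued maps.
Further consequences follow on taking $g$ to be an embedding.
Let $f\colon Y \to X$ be as in that theorem, regard $Y$ as a subset of the Hilbert space $\ell^2$, and fix $y_0 \in Y$.
For each $n \geq 1$, we obtain a map $s_n\colon X \to \ell^2$ with $s_n(f(y_0))=y_0$, every point of whose graph is at distance less than $1/n$ from some pair $(f(y),y)$.
The set $Y \cup \bigcup_n s_n(X)$ is then compact.
Furthermore, along any subsequence, and for any points $x_n \in X$,
\begin{equation}
\label{eq:converge}
s_n(x_n) \to y \qquad \Rightarrow \qquad y \in Y \text{ and } x_n \to f(y).
\end{equation}
We shall use the fact that any sequence of subcontinua of a compact space has a subsequence converging to a continuum in the Hausdorff metric~\cite{nadler}.

In general, products of confluent maps need not be confluent, as shown by T.~Ma\'ckowiak~\cite{mackowiak}.
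For the maps considered here, they are.

\begin{theorem}
\label{thm:product}
Let $f\colon Y \to X$ be a confluent map of continua, with $X$ atriodic and tree-like.
Then $f \times \id_M$ is confluent for every continuum $M$.
Consequently, the product of two confluent maps with chainable domains is confluent.
\end{theorem}
\begin{proof}
Let $C$ be a subcontinuum of $X \times M$ containing a point $(f(y_0),m_0)$, and take the maps $s_n$ as above.
The continua $(s_n \times \id_M)(C)$ all contain $(y_0,m_0)$.
Passing to a subsequence, suppose that they converge to a continuum $B$.
By~\eqref{eq:converge}, $B$ is included in $Y \times M$ and is mapped into $C$.
If $(x,m) \in C$, some subsequence of the points $s_n(x)$ converges to a point $y$; then $(y,m) \in B$, and $f(y)=x$ by~\eqref{eq:converge}.
Thus $B$ contains $(y_0,m_0)$ and is mapped onto $C$.
The second statement follows from the first and Lemma~\ref{lma:image}, on writing $f \times f'$ as the composition of $f \times \id$ and $\id \times f'$.
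\end{proof}

A continuum $Y$ has \emph{span zero}~\cite{lelek64} if every subcontinuum of $Y \times Y$ whose two projections coincide meets the diagonal.
Such continua are tree-like~\cite{lelek79}.
They include the chainable continua, and by Hoehn's example the inclusion is strict.

\begin{theorem}
\label{thm:span}
Every confluent image of a continuum of span zero has span zero.
\end{theorem}
\begin{proof}
Let $f\colon Y \to X$ be confluent, where $Y$ has span zero.
We first recall why $Y$ is atriodic.
Suppose $C_1,C_2,C_3$ are subcontinua with a common point, let $D_i$ be the union of the two other than $C_i$, and suppose there exist points $p_i \in C_i \setminus D_i$ for $i=1,2,3$.
For $i \neq j$, the continua $\{p_i\} \times D_i$ and $D_j \times \{p_j\}$ meet at $(p_i,p_j)$.
The union of all six of these sets is therefore a continuum.
It is symmetric and misses the diagonal, a contradiction.

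By Lemma~\ref{lma:image}, then, $X$ is atriodic and tree-like, and we may take the maps $s_n$ as above.
Let $C$ be a subcontinuum of $X \times X$ both of whose projections equal $K$.
Both projections of the continuum $(s_n \times s_n)(C)$ equal $s_n(K)$.
Hence a subsequence of these continua converges to a continuum $B$ whose two projections coincide.
By~\eqref{eq:converge}, $B \subseteq Y \times Y$ and $(f \times f)(B) \subseteq C$.
Since $Y$ has span zero, $B$ contains a point $(y,y)$, and so $C$ contains $(f(y),f(y))$.
\end{proof}

We close by considering the hypotheses of Theorem~\ref{thm:sections}.
The zigzag of Sec.~\ref{sec:strolls} shows that confluence cannot be omitted.
Nor can tree-likeness.
Let $X$ and $Y$ be the unit circle in the complex plane, with $f(y)=y^2$ and $g(y)=y$, and let $\Omega$ consist of the pairs $(x,t)$ with $|t^2-x|<1$.
If $s$ had graph included in $\Omega$, then $s^2$ would have winding number one, which is impossible.
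Atriodicity, on the other hand, enters the proof of that theorem only through Lemma~\ref{lma:exits}, and we do not know whether it is needed.

\end{document}
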